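\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{obs}{Remark}[section]
\newtheorem{coro}{Corollary}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Kc}{\mathcal K}
\newcommand{\ep}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Spectrum and blow-up for fKdV]{Spectrum, asymptotic behaviour and blow-up near the ground states of the fractional KdV equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the equation $u_t+uu_x-D^\alpha u_x=0$ near its ground states in the whole unstable range $\frac13<\alpha\le\frac12$. We determine the point spectrum of the linearized operator, and show in particular that it has no nonzero embedded eigenvalue. We deduce that, for $\alpha<\frac12$, a solution either leaves a fixed neighborhood of the orbit of the ground state or converges locally to a solitary wave. For $\alpha=\frac12$ we prove that every solution with negative energy and mass slightly above that of the ground state blows up in finite time. The data are only required to lie in the energy space, and the lifespan is at most $C|E(u_0)|^{-3}$.
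\end{abstract}

\maketitle

\section{Introduction}

We consider real solutions of the fractional Korteweg-de Vries equation (fKdV)
\begin{equation}\label{fkdv}
u_t+uu_x-D^\alpha u_x=0,\qquad \widehat{D^\alpha f}(\xi)=|\xi|^\alpha\widehat f(\xi),\qquad \tfrac13<\alpha\le\tfrac12 ,
\end{equation}
on the line. Smooth solutions conserve the $L^2$-norm $\|u\|$ and the energy
$$
E(u)=\frac12\|D^{\alpha/2}u\|^2-\frac16\int_\R u^3dx .
$$
The scaling $u\mapsto\mu^\alpha u(\mu x,\mu^{1+\alpha}t)$ preserves the equation, which is $L^2$-critical for $\alpha=\frac12$ and $L^2$-supercritical for $\alpha<\frac12$.

Let $Q$ be the ground state of $D^\alpha Q+Q=\frac12Q^2$. With $Q_c(x)=cQ(c^{1/\alpha}x)$, $c>0$, the function $Q_c(x-ct)$ solves (\ref{fkdv}). Put
$$
\Lc=D^\alpha+1-Q,\qquad \Lambda f=\alpha f+xf' .
$$
We use the following results of Frank and Lenzmann \cite{FL}; see also \cite[Sections 1 and 2.1]{A}.
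\begin{enumerate}
\item[(G1)] $Q$ is even, positive, decreasing on $(0,\infty)$, and belongs to every $H^k$. Moreover $Q+|xQ'|\le C\jb{x}^{-1-\alpha}$.
\item[(G2)] $\Lc$ has exactly one negative eigenvalue. It is simple and its eigenfunction is even. The kernel of $\Lc$ is spanned by $Q'$. Also $\Lambda Q\in H^{1+\alpha}$ and $\Lc\Lambda Q=-\alpha Q$.
\item[(G3)] If $\alpha=\frac12$, then $E(Q)=0$ and
\begin{equation}\label{GN}
\int_\R|f|^3dx\le3\frac{\|f\|}{\|Q\|}\|D^{1/4}f\|^2 ,
\end{equation}
with equality only for $f=\beta Q(\mu(\cdot+z))$.
\end{enumerate}

The ground states are (conditionally) orbitally stable for $\alpha>\frac12$ \cite{LPS,A}. For $\frac13<\alpha<\frac12$, the linear instability criterion of Angulo \cite[Theorem 1.2, Corollary 1.1]{A} shows that $\partial_x\Lc$ has a positive eigenvalue, as does the index theory of Kapitula and Stefanov \cite{KSt}. Orbital instability in this range was proved by Varholm, Wahl\'en and Walsh \cite{VWW}; see Ria\~no and Roudenko \cite{RR} for other powers and dimensions. Neither that criterion nor index theory (see also \cite{LZ}) detects imaginary eigenvalues with positive Krein signature. Such eigenvalues have been excluded for the generalized KdV, Benjamin-Ono and generalized BBM equations \cite{Ma,KM,CDM}, where the solitary wave is explicit.

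For $\alpha=\frac12$, Klein and Saut \cite{KS} observed blow-up numerically and conjectured that it occurs; the conjecture is recalled in \cite{MPV}. Angulo \cite[Theorem 3.1]{A} proved a ``stability of the blow-up'': a solution with $E(u_0)\le0$ starting near $Q$ stays near $Q$ up to scaling and translation. That theorem does not assert that any solution blows up. For the critical generalized KdV equation, blow-up of negative energy solutions near the ground state is due to Merle \cite{Me}. It happens in finite time if the data decay on the right \cite{MM,MMR}. Kenig, Martel and Robbiano \cite{KMR} obtained blow-up in finite or infinite time for critical equations with $\alpha$ close to $2$. Martel and Pilod \cite{MP} constructed a minimal mass blow-up solution of the modified Benjamin-Ono equation. For the quadratic equation with negative $\alpha$, gradient blow-up is known; see \cite{OP} and its references.

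Our first result completes the linear instability theorem of \cite{A}.

\begin{teo}\label{tspec}$[${\bf Point spectrum}$]$
Consider $\partial_x\Lc$ on $L^2(\R;\mathbb C)$ with domain $H^{1+\alpha}$. If $\frac13<\alpha<\frac12$, its eigenvalues are $0$ and one pair $\pm z_0$, where $z_0>0$ and $\pm z_0$ are algebraically simple. If $\alpha=\frac12$, its only eigenvalue is $0$.
\end{teo}

Before stating the nonlinear results we must specify a class of solutions, since well-posedness in the energy space $H^{\alpha/2}$ is not available. For $\alpha=\frac12$, the local theory of Molinet, Pilod and Vento \cite{MPV} requires data in $H^s$ with $s>\frac34$. Let $c_\alpha>0$ be the constant in
$$
D^\alpha f(x)=c_\alpha\int_\R\frac{f(x)-f(y)}{|x-y|^{1+\alpha}}dy .
$$
For $\psi\in C_b^\infty(\R)$ and $u\in H^{\alpha/2}$ set
\begin{equation}\label{K}
\Kc_\psi(u)=\frac{(1+\alpha)c_\alpha}2\iint\frac{\psi(x)-\psi(y)}{x-y}\,\frac{(u(x)-u(y))^2}{|x-y|^{1+\alpha}}dxdy+\int(D^\alpha\psi')u^2dx .
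\end{equation}
We check in Section 3.1 that $\Kc_\psi(u)=-2\int\psi uD^\alpha u_x\,dx$ for smooth $u$.

\begin{defi}\label{adm}
An \emph{admissible solution} on $[0,T)$ is a distributional solution
$u\in C([0,T);L^2)\cap L^\infty_{loc}([0,T);H^{\alpha/2})$
of (\ref{fkdv}) with the following properties. For all $t$, $\|u(t)\|=\|u_0\|$ and $E(u(t))\le E(u_0)$, where $u_0=u(0)$. For $0\le t_1<t_2<T$ and $\psi\in C^1([t_1,t_2];C_b^\infty)$ with $\psi_x\ge0$,
\begin{equation}\label{loc}
\Big[\int\psi u^2dx\Big]_{t_1}^{t_2}\le\int_{t_1}^{t_2}\Big(\int\psi_tu^2dx-\Kc_\psi(u)+\frac23\int\psi_xu^3dx\Big)dt .
\end{equation}
It is \emph{maximal} if $T=\infty$ or $\limsup_{t\to T}\|D^{\alpha/2}u(t)\|=\infty$.
\end{defi}

Every $u_0\in H^{\alpha/2}$ generates a maximal admissible solution. If $u_0\in H^s$, $s>\frac32$, every such solution equals the classical one as long as the latter exists (Proposition \ref{exist}). The next two theorems hold for all admissible solutions, so uniqueness is not needed.

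\begin{teo}\label{tdich}$[${\bf Escape or convergence}$]$
Let $\frac13<\alpha\le\frac12$. There are $\delta_0,C>0$ with the following property. Let $u$ be a maximal admissible solution such that
$$
\delta:=\sup_{0\le t<T}\ \inf_{z\in\R}\|u(\cdot+z,t)-Q\|_{H^{\alpha/2}}\le\delta_0 .
$$
Then $T=\infty$, and there are $C^1$ functions $c(t)$, $x(t)$ with $|c(t)-1|\le C\delta$ such that $r(t)=u(\cdot+x(t),t)-Q_{c(t)}$ satisfies
$$
\int_0^\infty\!\!\int_\R\frac{r(y,t)^2}{\jb{y}^{1+\alpha}}dydt\le C\delta^2,\qquad r(t)\rightharpoonup0\ \text{ in }H^{\alpha/2},\qquad x'(t)-c(t)\to0
$$
as $t\to\infty$. If $\alpha<\frac12$, then $c(t)$ has a limit $c_+$, so that $u(\cdot+x(t),t)\to Q_{c_+}$ in $L^2_{loc}$.
\end{teo}

\begin{teo}\label{tblow}$[${\bf Finite time blow-up for the critical fKdV equation}$]$
Let $\alpha=\frac12$. There are $\beta_0,C>0$ with the following property. Suppose that
\begin{equation}\label{data}
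u_0\in H^{1/4}(\R),\qquad E(u_0)<0,\qquad\|u_0\|\le\|Q\|+\beta_0 .
\end{equation}
Then every admissible solution on $[0,T)$ with datum $u_0$ satisfies
$$
T\le C|E(u_0)|^{-3}.
$$
If the solution is maximal, then $\|D^{1/4}u(t)\|\ge C^{-1}(T-t)^{-1/6}$ for all $t<T$, $\|u(t)\|_{L^\infty}\to\infty$ as $t\to T$, and
$$
\liminf_{t\to T}\,(T-t)^{1/2}\|D^{1/4}u(t)\|\le C|E(u_0)|^{-1}.
$$
\end{teo}

\begin{coro}\label{cor}$[${\bf Instability by blow-up}$]$
Let $\alpha=\frac12$ and $s>\frac32$. If $u_0\in H^s$ satisfies (\ref{data}), the classical solution has a finite maximal time of existence $T^*\le C|E(u_0)|^{-3}$. This applies to $u_0=(1+\epsilon)Q_c$ for all $c>0$ and all small $\epsilon>0$.
\end{coro}

\begin{obs}
\begin{enumerate}
\item[(1)] No spatial decay is assumed in Theorem \ref{tblow}. The threshold $\|Q\|$ is optimal, since by (\ref{GN}) admissible solutions with $\|u_0\|<\|Q\|$ stay bounded in $H^{1/4}$.
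\item[(2)] We do not prove that $T^*$ equals the time $T$ at which the energy norm blows up, only that $T^*\le T$. We also do not determine the exact blow-up rate. Blow-up for zero energy, for large mass, and for $\alpha<\frac12$ is not treated here.
\end{enumerate}
\end{obs}

To prove Theorem \ref{tspec} we write a virial identity for the dual variable $\Lc w$, an idea of Martel \cite{Ma} that was also used in \cite{KM,KMR}. The new point is the weight $x|x|^{1+\alpha}$. It can be used because the dual eigenfunction has mean zero, and it reduces the problem to the positivity of $\Lc$ on \emph{odd} functions. The comparison is made with the Mellin transform, as in the proof of the fractional Hardy inequality \cite{H}, and needs no quantitative information on $Q$.

For the nonlinear results we close a virial estimate with a smoothing estimate, following the virial--Kato method of Cuccagna, Del Santo and Maeda \cite{CDM}. Here the weights are polynomial, as in \cite{KMR}, and they are arranged so that the scale of the wave may tend to zero. Passing from a resolvent bound to a time-integrated bound by Plancherel's theorem is a familiar device in control theory \cite{BZ}.

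Section 2 contains the proof of Theorem \ref{tspec}. Section 3 establishes the smoothing estimate and Theorem \ref{tdich}. Section 4 is devoted to blow-up.

\medskip
\noindent\textbf{Notation.} We write $\jb{x}=(1+x^2)^{1/2}$ and $L^2_k=\{f:\jb{x}^kf\in L^2\}$. The $L^2$ inner product is $\jb{f,g}$. The space $C^\infty_b$ consists of the smooth functions that are bounded together with all their derivatives. Constants in $\lesssim$ and $\approx$ depend only on $\alpha$ unless we say otherwise. We use Hardy's inequality in the following form: if $k>\frac12$, $g'\in L^2_k$ and $g\to0$ at $\pm\infty$, then $g\in L^2_{k-1}$.

\section{Point spectrum of the linearized fKdV equation}

Throughout this section,
$$
\theta=2+\alpha,\qquad\varphi(x)=x|x|^{1+\alpha}.
$$
By (G2), $\Lc$ is nonnegative on odd functions.

\subsection{A convexity property of the ground state}

\begin{lema}\label{convex}
The function $r\mapsto Q(\sqrt r)$ is convex on $(0,\infty)$. Consequently,
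\begin{equation}\label{dil}
Q(\tfrac43x)\ge Q(x)+\tfrac1\theta xQ'(x),\qquad x\in\R .
\end{equation}
\end{lema}

\begin{proof}
To an odd function $g$ associate the radial function $g(|X|)/|X|$ on $\R^3$. Its Fourier transform is a constant multiple of $\widehat g(|\Xi|)/|\Xi|$. So this map is a multiple of a unitary map onto the radial functions, and it intertwines $D^\alpha$ and multiplication by $Q$. Hence the quadratic form of $D^\alpha+1-Q(|X|)$ is nonnegative on radial functions in $H^{\alpha/2}(\R^3)$. It vanishes only on multiples of $G(X)=-Q'(|X|)/|X|\ge0$.

Symmetric decreasing rearrangement does not increase this form, by the fractional P\'olya--Szeg\H o inequality \cite{AL} and the Hardy--Littlewood inequality. Thus $G$ equals its rearrangement, and $-Q'(x)/x$ is nonincreasing for $x>0$. This is the claimed convexity.

The tangent line inequality now gives $Q(\frac43x)\ge Q(x)+\frac7{18}xQ'(x)$. Since $xQ'\le0$ and $\frac7{18}<\frac25\le\frac1\theta$, we obtain (\ref{dil}).
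\end{proof}

\subsection{A weighted commutator inequality}

\begin{lema}\label{mellin}
Let $v\in H^{2}$ be real and either even or odd, with $v,\,v',\,D^\alpha v'\in L^2_{5/2}$. Let $h$ be the odd function that equals $x^{(1+\alpha)/2}v(x)$ for $x>0$. Then
\begin{equation}\label{comm}
-2\int_\R\varphi\,v\,D^\alpha v'\,dx\ge0.92\,\theta\,\|D^{\alpha/2}h\|^2 .
\end{equation}
\end{lema}

\begin{proof}
\emph{Step 1: Mellin symbols.} Let $\Mc f(z)=\int_0^\infty f(x)x^{z-1}dx$. If $f,\widehat f\in L^1$ and $0<\re z<1$, the classical formulas for Fourier transforms of powers give
$$
\Mc\widehat f(z)=2\Gamma(z)\cos\tfrac{\pi z}2\,\Mc f(1-z)\quad\text{or}\quad\Mc\widehat f(z)=-2i\Gamma(z)\sin\tfrac{\pi z}2\,\Mc f(1-z),
$$
for $f$ even or odd respectively. Define
$$
C_+(\zeta)=\frac{\Gamma(\alpha-\zeta)\cos\frac{\pi(\alpha-\zeta)}2}{\Gamma(-\zeta)\cos\frac{\pi\zeta}2},\qquad
C_-(\zeta)=\frac{\Gamma(\alpha-\zeta)\sin\frac{\pi(\zeta-\alpha)}2}{\Gamma(-\zeta)\sin\frac{\pi\zeta}2}.
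$$
The reflection formula gives $C_\pm(\zeta)=C_\pm(\alpha-1-\zeta)$ and
\begin{equation}\label{diff}
C_+(\zeta)-C_-(\zeta)=-\tfrac2\pi\sin\tfrac{\pi\alpha}2\,\Gamma(\alpha-\zeta)\Gamma(1+\zeta).
\end{equation}

Let $G=D^\alpha v$. Then $G\in H^1$, and $G\in L^2_{3/2}$ by Hardy's inequality. So $\Mc G$ and $\Mc v$ are holomorphic for $0<\re z<2$. Applying the formulas above to $v$ and $G$, we find
$$
\Mc G(z)=C_\pm(\alpha-z)\,\Mc v(z-\alpha),
$$
with the sign $+$ for even $v$ and $-$ for odd $v$. This holds first for $\alpha<\re z<1$, and then for $\alpha<\re z<2$ by analytic continuation. Also $\Mc G'(z+1)=-z\Mc G(z)$.

Both $xv$ and $x^\theta G'$ belong to $L^2((0,\infty),dx/x)$. Plancherel's theorem, with $z=1+\alpha-i\eta$, therefore yields
\begin{gather*}
-2\int_\R\varphi vG'dx=\frac1\pi\int_\R m_\pm(\eta)|\Mc v(1-i\eta)|^2d\eta,\\
m_\pm(\eta)=2\re\big[(1+\alpha-i\eta)C_\pm(-1+i\eta)\big].
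\end{gather*}
Next, $h\in L^1\cap H^1$ and $\Mc h(\frac{1-\alpha}2-i\eta)=\Mc v(1-i\eta)$. With $\zeta_0=\frac{\alpha-1}2$, the same formulas give
$$
\|D^{\alpha/2}h\|^2=\frac1\pi\int_\R C_-(\zeta_0+i\eta)|\Mc v(1-i\eta)|^2d\eta .
$$
It remains to prove that, for $\eta>0$ (all three symbols are even),
\begin{equation}\label{sym}
m_+(\eta)\ge m_-(\eta)\ge0.92\,\theta\,C_-(\zeta_0+i\eta).
\end{equation}

\emph{Step 2: the first inequality.} By (\ref{diff}),
$$
m_+(\eta)-m_-(\eta)=-\tfrac4\pi\sin\tfrac{\pi\alpha}2\,|\Gamma(i\eta)|^2\re\frac{\Gamma(\theta+i\eta)}{\Gamma(i\eta)}.
$$
The continuous argument of $\Gamma(p+i\eta)/\Gamma(i\eta)$ increases with $p\ge0$, because its derivative is $\sum_{n\ge0}\eta/((n+p)^2+\eta^2)$. It equals $\frac\pi2$ at $p=1$ and is less than $\frac{3\pi}2$ at $p=3$. Since $1<\theta<3$, the real part above is negative.

\emph{Step 3: dependence on $\eta$.} The number $C_-(\zeta)$ is the value at $x=1$ of $D^\alpha(\operatorname{sgn}x\,|x|^\zeta)$. Thus, for $-2<\re\zeta<\alpha$,
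$$
C_-(\zeta)=c_\alpha\int_0^\infty\Big(\frac{1-r^\zeta}{|1-r|^{1+\alpha}}+\frac{1+r^\zeta}{(1+r)^{1+\alpha}}\Big)dr .
$$
For $0<r<1$ put $J(r)=(1-r)^{-1-\alpha}-(1+r)^{-1-\alpha}>0$ and $P(r)=1-\cos(\eta\log r)\ge0$. Substituting $r\mapsto1/r$ on $(1,\infty)$, we get
\begin{align}
C_-(\zeta_0+i\eta)&=C_-(\zeta_0)+2c_\alpha\int_0^1P\,r^{\frac{1+\alpha}2}J\,\frac{dr}r,\label{levy}\\
C_-(-1+i\eta)&=C_-(-1)+c_\alpha\int_0^1\big[P(1+r^{1+\alpha})-i\sin(\eta\log r)(1-r^{1+\alpha})\big]J\,\frac{dr}r .\notag
\end{align}
Since $\eta\sin(\eta\log r)=rP'(r)$, an integration by parts, with vanishing boundary terms, gives
$$
m_-(\eta)=2(1+\alpha)C_-(-1)+2c_\alpha\int_0^1P\,\big[(1+\alpha)J+(r-r^\theta)J'\big]\frac{dr}r .
$$
Now $J'\ge(1+\alpha)J/(1-r)$. Also $(1-r^\theta)/(1-r)\ge\theta r^{(\theta-1)/2}$, which is the inequality $\sinh\theta t\ge\theta\sinh t$. So the last bracket is at least $(1+\alpha)\theta r^{(1+\alpha)/2}J$. Comparing with (\ref{levy}), we see that (\ref{sym}) follows if
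$$
\rho(\alpha):=\frac{2(1+\alpha)C_-(-1)}{(2+\alpha)C_-(\zeta_0)}\ge0.92 .
$$

\emph{Step 4: the constant.} By the duplication and reflection formulas,
$$
\rho(\alpha)=\frac{2(1+\alpha)}{2+\alpha}\cdot\frac{\sqrt\pi\,\Gamma(1+\frac\alpha2)\,\Gamma(\frac{3-\alpha}4)^2}{\Gamma(\frac{1-\alpha}2)\,\Gamma(\frac{3+\alpha}4)^2}.
$$
Hence $\rho'/\rho$ equals
$$
\frac1{(1+\alpha)(2+\alpha)}-\frac12\sum_{n\ge0}\Big(\frac1{n+1+\frac\alpha2}+\frac1{n+\frac{1-\alpha}2}-\frac1{n+\frac{3+\alpha}4}-\frac1{n+\frac{3-\alpha}4}\Big).
$$
Every term of the series is positive, by convexity of $1/t$. Keeping only $n=0$, we get for $\frac13\le\alpha\le\frac12$
$$
\frac{\rho'}\rho\le\frac9{28}-\Big(\frac25+\frac32-\frac{48}{35}\Big)<0 .
$$
Therefore
$$
\rho(\alpha)\ge\rho(\tfrac12)=\frac{3(\sqrt2-1)\Gamma(\frac14)^2}{10\sqrt\pi}>0.92,
$$
because $\Gamma(\frac14)>3.625$.
\end{proof}

\subsection{Absence of embedded eigenvalues}

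The nonlinear theory needs the following statement, which also excludes slowly decaying solutions. Set $\sigma=\frac{1-\alpha}2$. Since $\sigma<\frac12$, nonzero constants do not belong to $L^2_{-\sigma}$. On that space $D^\alpha$ is defined by duality.

\begin{prop}\label{liou}
Let $\tau\in\R$ and $\mu_1,\mu_2\in\mathbb C$. If $w\in L^2_{-\sigma}(\R;\mathbb C)$ satisfies
\begin{equation}\label{eig}
\partial_x\Lc w-i\tau w=\mu_1\Lambda Q+\mu_2Q'
\end{equation}
in the sense of distributions, then $w\in\operatorname{span}\{\Lambda Q,Q'\}$. If moreover $\tau\ne0$ and $\mu_1=\mu_2=0$, then $w=0$.
\end{prop}

\begin{proof}
\emph{The case $\tau=0$.} Here $\Lc w$ is a bounded function with limits at $\pm\infty$. They differ by $\mu_1\int\Lambda Q=\mu_1(\alpha-1)\int Q$. Test $\Lc w$ against $\chi_R=R^{-1}\chi(\cdot/R)$, where $\chi\in C_0^\infty$ has integral $1$ and is supported in $(1,2)$ or in $(-2,-1)$. Since $\|\Lc\chi_R\|_{L^2_\sigma}=O(R^{\sigma-1/2})$, both limits vanish. So $\mu_1=0$ and $(D^\alpha+1)w=Qw+\mu_2Q\in L^2$. Then $w$ differs from an $H^\alpha$ function by a polynomial in $L^2_{-\sigma}$, which must be zero. By (G2), $w+\frac{\mu_2}\alpha\Lambda Q$ is a multiple of $Q'$.

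\emph{The case $\tau\ne0$.} The operator $\partial_x\Lc-i\tau$ is invertible on $\operatorname{span}\{\Lambda Q,Q'\}$. So we may assume $\mu_1=\mu_2=0$, and we must show that $w=0$.

We first prove decay. With $\Omega(\xi)=\xi(1+|\xi|^\alpha)$, the equation reads
$$
(\Omega-\tau)\widehat w=\xi\,\widehat{Qw}.
$$
The function $\Omega-\tau$ has exactly one zero $\xi_0$, which is simple and nonzero. Let $\chi\in C_0^\infty$ equal $1$ near $\xi_0$ and vanish near $0$. Put $M=(1-\chi)\xi/(\Omega-\tau)$, so that $(1-\chi)\widehat w=M\widehat{Qw}$. Away from the origin, $M$ is smooth with bounded derivatives. Near the origin $M'''=O(|\xi|^{\alpha-1})$, so $M\in H^{5/2}_{loc}$. Thus $M(D)$ is bounded on $L^2_k$ for $0\le k\le\frac52$.

Suppose that $w\in L^2_j$ with $j\ge-\sigma$. Then $Qw\in L^2_{j+1+\alpha}$, and $j+1+\alpha>\frac12$. The function $g=e^{-i\xi_0x}\chi(D)w$ belongs to $L^2_{-\sigma}$, and the equation shows that $g'\in L^2_{j+1+\alpha}$. So $g$ has limits at $\pm\infty$, and they vanish. By Hardy's inequality, $g\in L^2_{j+\alpha}$. Hence $w\in L^2_{\min(j+\alpha,5/2)}$, and by iteration $w\in L^2_{5/2}$. Since $M=O(|\xi|^{-\alpha})$ at infinity, we also get $w\in H^k$ for all $k$.

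Put $v=\Lc w/(i\tau)$. Then
\begin{equation}\label{dual}
v'=w,\qquad\Lc v'=i\tau v .
\end{equation}
From $\Lc Q'=0$ we get $\int Qw=-\int Q'v=0$. By Hardy's inequality, $Qw=f'$ with $f\in L^2_{5/2}$. Now
$$
\widehat v=M\widehat f+\chi\,\widehat w/(i\xi),
$$
so $v\in L^2_{5/2}$. By (\ref{dual}), also $D^\alpha v'\in L^2_{5/2}$.

Multiply the second equation in (\ref{dual}) by $-2\varphi\overline v$, integrate, and take the real part:
\begin{equation}\label{vir}
-2\re\int\varphi\overline v\,D^\alpha v'dx+\theta\int|x|^{1+\alpha}\Big(1-Q-\frac{xQ'}\theta\Big)|v|^2dx=0 .
\end{equation}
The left side is the sum of the same expression over the even and odd parts of $\re v$ and $\operatorname{Im}v$. Take one of these four parts, and let $h$ be the odd function of Lemma \ref{mellin}. By (\ref{comm}) and (\ref{dil}), its contribution to (\ref{vir}) is at least
$$
\theta\Big(0.92\,\|D^{\alpha/2}h\|^2+\int\big(1-Q(\tfrac43x)\big)h^2dx\Big).
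$$
The nonnegativity of $\Lc$ on the odd function $h(\frac34\,\cdot)$ reads
$$
(\tfrac34)^\alpha\|D^{\alpha/2}h\|^2+\int\big(1-Q(\tfrac43x)\big)h^2dx\ge0 .
$$
Since $(\frac34)^\alpha\le(\frac34)^{1/3}<0.91$, each contribution is at least $0.01\,\theta\|D^{\alpha/2}h\|^2$. So all four parts vanish, and $w=v'=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tspec}]
We have $\partial_x\Lc Q'=0$, and Proposition \ref{liou} excludes nonzero imaginary eigenvalues. The rest is the usual index argument. The eigenvalues are symmetric under $z\mapsto\overline z$ and, by the reflection $x\mapsto-x$, under $z\mapsto-z$.

Let $V$ be a finite dimensional invariant subspace on which all eigenvalues of $\partial_x\Lc$ have positive real part. The Hermitian form $\jb{\Lc\cdot,\cdot}$ is conserved by the linear flow on $V$, and this flow tends to zero as $t\to-\infty$. So the form vanishes on $V$. If $\dim V\ge2$, some nonzero $w\in V$ is orthogonal to the negative eigenfunction of $\Lc$. Then $w\in\ker\Lc$, which is impossible in $V$. Hence there is at most one eigenvalue with positive real part, and it is real and algebraically simple. For $\alpha<\frac12$ it exists, by \cite[Corollary 1.1]{A}.

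Let $\alpha=\frac12$, and suppose that $w$ is an eigenfunction for such an eigenvalue. Both $w$ and $\Lambda Q$ are orthogonal to $Q$. So the form vanishes on $\operatorname{span}\{w,\Lambda Q\}$. As above, a nontrivial combination $\beta_1w+\beta_2\Lambda Q$ is a multiple of $Q'$. Applying $(\partial_x\Lc)^2$ gives $\beta_1=0$, and then parity gives $\beta_2=0$. This is a contradiction.
\end{proof}

\section{Behaviour of solutions near the ground state}

\subsection{Admissible solutions}

For smooth bounded $f$, an integration by parts gives
$$
D^\alpha f'(x)=-(1+\alpha)c_\alpha\int\frac{f(x)-f(y)-f'(x)(x-y)}{(x-y)|x-y|^{1+\alpha}}dy .
$$
Applying this to $\psi u$, $u$ and $\psi$, we obtain
$$
[\partial_xD^\alpha,\psi]u(x)=(1+\alpha)c_\alpha\int\frac{\psi(x)-\psi(y)}{x-y}\,\frac{u(x)-u(y)}{|x-y|^{1+\alpha}}dy+u(x)D^\alpha\psi'(x).
$$
Pairing with $u$ shows that $\Kc_\psi(u)=-2\int\psi uD^\alpha u_x\,dx$ for smooth $u$. Thus smooth solutions satisfy (\ref{loc}) with equality.

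\begin{prop}\label{exist}
Every $u_0\in H^{\alpha/2}$ is the datum of a maximal admissible solution. If $u_0\in H^s$, $s>\frac32$, and $\tilde u\in C([0,T^*);H^s)$ is the classical solution, then every maximal admissible solution with datum $u_0$ satisfies $T\ge T^*$ and $u=\tilde u$ on $[0,T^*)$.
\end{prop}

\begin{proof}
We regularize and use compactness, in the spirit of \cite{GV}. For $0<\nu\le1$ solve
$$
u^\nu_t=\partial_x\big(D^\alpha u^\nu+\nu\partial_x^4u^\nu-\tfrac12(u^\nu)^2\big)
$$
with data $u_0^\nu\in H^\infty$ such that $u^\nu_0\to u_0$ in $H^{\alpha/2}$ and $\nu\|\partial_x^2u^\nu_0\|^2\to0$. The conserved quantities $\|u^\nu\|$ and $E(u^\nu)+\frac\nu2\|u^\nu_{xx}\|^2$ control the $H^2$-norm. So the classical energy method gives a global smooth solution.

The bound on $\|u^\nu\|$ makes $u^\nu$ uniformly Lipschitz in time with values in $H^{-5}$. Since $\frac\alpha2>\frac16$, interpolation gives $\|u^\nu(t)-u^\nu_0\|_{L^3}\le C_Bt^\vartheta$, for some $\vartheta>0$, as long as $\|u^\nu\|_{H^{\alpha/2}}\le B$. Energy conservation and a continuity argument then bound $\|u^\nu\|_{H^{\alpha/2}}^2+\nu\|u^\nu_{xx}\|^2$ on an interval $[0,T_0]$, uniformly for small $\nu$. The time $T_0$ depends only on an upper bound for $\|u_0\|_{H^{\alpha/2}}$.

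For any $\psi$, the function $u^\nu$ satisfies (\ref{loc}) with equality once we add to the integrand
$$
\nu\int\big(-5\psi_x(u^\nu_{xx})^2+5\psi_{xxx}(u^\nu_x)^2-(\partial_x^5\psi)(u^\nu)^2\big)dx .
$$
Take $\psi=\chi(x/R)$, with $\chi=0$ near $0$ and $\chi=1$ for $|x|\ge1$. This shows that the mass in $\{|x|>R\}$ tends to zero as $R\to\infty$, uniformly in $\nu$ and $t$. Hence a subsequence converges in $C([0,T_0];L^2\cap L^3)$.

The limit solves (\ref{fkdv}), conserves the mass and satisfies the energy inequality. If $\psi_x\ge0$, the first added term is nonpositive and the other two tend to zero. Fatou's lemma, applied to the double integral in (\ref{K}), then gives (\ref{loc}). Iterating the construction produces a maximal admissible solution.

Finally, the weak formulation and mass conservation give
$$
\frac d{dt}\|u-\tilde u\|^2=-2\frac d{dt}\jb{u,\tilde u}=-\int(u-\tilde u)^2\tilde u_x\,dx .
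$$
By Gronwall's lemma, $u=\tilde u$ while both are defined. Maximality of $u$ gives $T\ge T^*$.
\end{proof}

\subsection{Modulation parameters}

Define
$$
\mathcal T_\delta=\Big\{u\in H^{\alpha/2}:\inf_{\lambda>0,\,z\in\R}\|\lambda^\alpha u(\lambda\cdot+z)-Q\|_{H^{\alpha/2}}\le\delta\Big\}.
$$
Fix $Z_1,Z_2\in C_0^\infty$, with $Z_1$ even, $Z_2$ odd, and $\jb{\Lambda Q,Z_1}=\jb{Q',Z_2}=1$. Let $u$ be an admissible solution with values in $\mathcal T_\delta$, where $\delta$ is small. The equation gives $u\in C^1([0,T);H^{-2})$. By the implicit function theorem there are $C^1$ functions $\lambda(t)>0$ and $x(t)$ such that
\begin{gather}
\ep(y,t)=\lambda^\alpha u(\lambda y+x(t),t)-Q(y),\notag\\
\jb{\ep,Z_1}=\jb{\ep,Z_2}=0,\qquad\|\ep\|_{H^{\alpha/2}}\lesssim\delta .\label{orth}
\end{gather}
Introduce the time $s$ by $ds=\lambda^{-1-\alpha}dt$, and put $a=\lambda_s/\lambda$ and $b=x_s/\lambda-1$. Then
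\begin{equation}\label{eps}
\ep_s=\partial_y\big(\Lc\ep-\tfrac12\ep^2\big)+a\Lambda(Q+\ep)+b\,\partial_y(Q+\ep).
\end{equation}

We use the Hilbert norms
$$
N(w)=\|\jb{y}^{-\frac{1+\alpha}2}w\|,\qquad\|f\|_Y=\|\jb{y}^{-2}f\|_{H^{-2}},
$$
and abbreviate $N=N(\ep)\lesssim\delta$. Duality, the identity $[\partial_yD^\alpha,y]=(1+\alpha)D^\alpha$ and the embedding $L^1\subset H^{-1}$ give
\begin{equation}\label{Y}
\begin{gathered}
\|w\|_Y+\|w'\|_Y+\|\Lambda w\|_Y+\|\partial_y\Lc w\|_Y\lesssim N(w),\\
\|\partial_y(w^2)\|_Y\lesssim N(w)^2 .
\end{gathered}
\end{equation}
Testing (\ref{eps}) against $Z_1$ and $Z_2$, we obtain
\begin{equation}\label{ab}
|a|+|b|\lesssim N .
\end{equation}

Let $\Pi f=f-\jb{f,Z_1}\Lambda Q-\jb{f,Z_2}Q'$ and $\mathcal A=\Pi\partial_y\Lc$. The operator $\Pi$ is bounded on $Y$, annihilates $\Lambda Q$ and $Q'$, and fixes $\ep_s$. Applying it to (\ref{eps}) gives
\begin{equation}\label{lin}
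\|\ep_s-\mathcal A\ep\|_Y\lesssim N^2 .
\end{equation}

\subsection{The virial estimate}

For $0<\kappa\le1$ let
$$
\phi(y)=y\jb{y}^{\alpha-1},\qquad\Psi_\kappa=\arctan(\kappa\phi),\qquad\omega_\kappa=\frac{\Psi_\kappa'}\kappa=\frac{\phi'}{1+\kappa^2\phi^2}.
$$
Since $\phi'=\alpha\jb{y}^{\alpha-1}+(1-\alpha)\jb{y}^{\alpha-3}$, we have, uniformly in $\kappa$,
\begin{equation}\label{w1}
\omega_\kappa\approx\frac{\jb{y}^{\alpha-1}}{1+\kappa^2\jb{y}^{2\alpha}},\qquad|\omega_\kappa'|\lesssim\frac{\omega_\kappa}{\jb y},\qquad|\Psi_\kappa|\lesssim\kappa\jb{y}^{\frac{1+\alpha}2}\omega_\kappa^{1/2}.
\end{equation}
We also have
\begin{equation}\label{w2}
|D^\alpha\omega_\kappa(y)|\lesssim\jb{y}^{-\alpha}\omega_\kappa(y)+\jb{y}^{-1-\alpha}\int_{|z|\le2\jb y}\omega_\kappa(z)dz\lesssim\jb{y}^{-\frac{1+\alpha}2}\omega_\kappa^{1/2}(y).
\end{equation}
For the first inequality, split the singular integral at $|z-y|=\jb y/2$. Use the bound on $\omega_\kappa'$ in the inner part, and $\omega_\kappa(z)\lesssim\omega_\kappa(y)$ for $|z|>2\jb y$. The second inequality follows from (\ref{w1}), since the integral equals $2\kappa^{-1}\Psi_\kappa(2\jb y)$.

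Define
$$
\|w\|_\kappa^2=\int\omega_\kappa|w|^2dy+\iint_{|y-z|<1}\omega_\kappa(y)\frac{|w(y)-w(z)|^2}{|y-z|^{1+\alpha}}dydz .
$$
This Hilbert norm increases as $\kappa$ decreases. For the intervals $I_j=(j,j+1)$ it satisfies
\begin{equation}\label{cells}
\sum_{j\in\mathbb Z}\omega_\kappa(j)\|w\|^2_{H^{\alpha/2}(I_j)}\lesssim\|w\|_\kappa^2 .
\end{equation}

From now on $[s_0,s_1]$ is a compact interval on which $u$ takes values in $\mathcal T_\delta$, and $\overline\lambda=\max_{[s_0,s_1]}\lambda$.

\begin{lema}\label{virial}
There are $\delta_1,C_1>0$ such that, for $\delta\le\delta_1$ and every $\kappa_0\in(0,1]$,
$$
\int_{s_0}^{s_1}\lambda^{1-\alpha}\|\ep\|^2_{\kappa_0}ds\le C_1\int_{s_0}^{s_1}\lambda^{1-\alpha}N^2ds+C_1\kappa_0^{-1}\delta^2\,\overline\lambda^{\,1-\alpha}.
$$
\end{lema}

\begin{proof}
Let $\kappa(s)=\kappa_0(\lambda/\overline\lambda)^\alpha\le\kappa_0$, $\Psi=\Psi_{\kappa(s)}$ and $F(s)=\lambda^{1-2\alpha}\int\Psi\ep^2dy$. In the sense of distributions in $s$,
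\begin{equation}\label{dF}
\begin{split}
\lambda^{2\alpha-1}F'\le{}&-(1+b)\int\Psi_y\ep^2-\Kc_\Psi(\ep)+\int(\Psi_s-ay\Psi_y)\ep^2\\
&+\int(\Psi_yQ-\Psi Q')\ep^2+\frac23\int\Psi_y\ep^3+2\int\Psi\ep\,(a\Lambda Q+bQ').
\end{split}
\end{equation}
For smooth solutions this is an equality, obtained from (\ref{eps}) by integration by parts. For an admissible solution, put $U=Q+\ep$ and write $\ep^2=U^2-2QU+Q^2$. Apply (\ref{loc}), with $\psi(x,t)=\Psi(y,s)$, to the term $U^2$. The other two terms are $C^1$ in $s$ and are differentiated using the weak formulation. The resulting right side agrees with that of (\ref{dF}) when $\ep$ is smooth. Both are continuous in $\ep\in H^{\alpha/2}$, so they agree in general.

We estimate the terms of (\ref{dF}), with constants independent of $\kappa$. Since $\Psi$ is increasing, (\ref{K}), (\ref{w1}), (\ref{w2}) and $|b|\le\frac12$ give
$$
(1+b)\int\Psi_y\ep^2+\Kc_\Psi(\ep)\ge c\kappa\|\ep\|^2_\kappa-C\kappa N\|\ep\|_\kappa .
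$$
The choice of $\kappa(s)$ makes the scaling term localized:
$$
\Psi_s-ay\Psi_y=a\kappa\,\frac{\alpha\phi-y\phi'}{1+\kappa^2\phi^2}=-a\kappa\,\frac{(1-\alpha)y\jb{y}^{\alpha-3}}{1+\kappa^2\phi^2}.
$$
As $\alpha\le\frac12$, this is $O(\kappa\jb{y}^{-1-\alpha})$. By (G1), so is $\Psi_yQ-\Psi Q'$. Hence the third and fourth terms are $O(\kappa N^2)$.

By (\ref{cells}) and the embedding $H^{\alpha/2}(I_j)\subset L^3(I_j)$,
$$
\int\Psi_y|\ep|^3\lesssim\kappa\|\ep\|_{L^3}\|\ep\|_\kappa^2\lesssim\kappa\delta\|\ep\|_\kappa^2 .
$$
Finally, $|\Psi|(|\Lambda Q|+|Q'|)\lesssim\kappa\jb{y}^{-(1+\alpha)/2}\omega_\kappa^{1/2}$ and $\jb y^{-(1+\alpha)/2}\in L^2$. With (\ref{ab}), the last term is $O(\kappa N\|\ep\|_\kappa)$.

For small $\delta$ we conclude that
$$
F'\le\lambda^{1-2\alpha}\kappa\big(-\tfrac c2\|\ep\|_\kappa^2+CN^2\big).
$$
Integrate, use $|F|\lesssim\delta^2\overline\lambda^{\,1-2\alpha}$ and $\|\ep\|_{\kappa_0}\le\|\ep\|_\kappa$, and divide by $\kappa_0\overline\lambda^{\,-\alpha}$.
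\end{proof}

\subsection{The smoothing estimate}

\begin{lema}\label{res}
For every $\gamma>0$ there are $\kappa_0\in(0,1]$ and $C_\gamma>0$ such that
$$
N(w)^2\le\gamma\|w\|^2_{\kappa_0}+C_\gamma\|(\mathcal A-i\tau)w\|_Y^2
$$
for all $\tau\in\R$ and all $w\in H^{\alpha/2}(\R;\mathbb C)$ orthogonal to $Z_1$ and $Z_2$.
\end{lema}

\begin{proof}
Otherwise there are $\tau_n\in\R$ and $w_n\perp Z_1,Z_2$ with
$$
N(w_n)=1,\qquad\|w_n\|^2_{1/n}\le\gamma^{-1},\qquad\|(\mathcal A-i\tau_n)w_n\|_Y\to0 .
$$
By (\ref{cells}), a subsequence converges in $L^2_{loc}$ to some $w$. By Fatou's lemma and (\ref{w1}), $w\in L^2_{-\sigma}$. Also, (\ref{w1}) gives
$$
\int_{|y|>R}\jb{y}^{-1-\alpha}|w_n|^2dy\lesssim\gamma^{-1}(R^{-2\alpha}+n^{-2}).
$$
Hence $N(w_n-w)\to0$ and $N(w)=1$.

By (\ref{Y}), $w_n\to w$ and $\mathcal Aw_n\to\mathcal Aw$ in $Y$. Since $w\ne0$, the sequence $\tau_n$ is bounded, and we may assume that it converges to some $\tau$. Then $\mathcal Aw=i\tau w$, which is an equation of the form (\ref{eig}). By Proposition \ref{liou}, $w\in\operatorname{span}\{\Lambda Q,Q'\}$. As $w\perp Z_1,Z_2$, we get $w=0$, a contradiction.
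\end{proof}

\begin{prop}\label{smooth}
There are $\delta_2,C>0$ such that, for $\delta\le\delta_2$,
\begin{equation}\label{main}
\int_{s_0}^{s_1}\lambda^{1-\alpha}N^2ds\le C\delta^2\,\overline\lambda^{\,1-\alpha}.
\end{equation}
\end{prop}

\begin{proof}
Call the left side $I$. The estimate is trivial if $s_1-s_0\le4$. Otherwise choose $\chi\in C_0^\infty(s_0,s_1)$ with $0\le\chi\le1$, $|\chi'|\le1$ and $\chi=1$ on $[s_0+2,s_1-2]$. Let $W=\chi\lambda^{(1-\alpha)/2}\ep$. By (\ref{Y}), (\ref{ab}) and (\ref{lin}),
$$
\|W_s-\mathcal AW\|_Y\lesssim\lambda^{\frac{1-\alpha}2}(\delta+|\chi'|)N .
$$
Take $\gamma=1/(2C_1)$, with $C_1$ from Lemma \ref{virial}, and take $\kappa_0$ from Lemma \ref{res}. This order is allowed because $C_1$ does not depend on $\kappa_0$.

Apply Lemma \ref{res} to the Fourier transform of $W$ in $s$, and integrate in $\tau$. All three norms are Hilbert norms, so Plancherel's theorem gives
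$$
\int N(W)^2ds\le\gamma\int\|W\|_{\kappa_0}^2ds+C_\gamma\int\|W_s-\mathcal AW\|^2_Yds .
$$
The two end intervals contribute $O(\delta^2\overline\lambda^{\,1-\alpha})$ to $I$. Using Lemma \ref{virial}, we arrive at
$$
I\le\tfrac12I+C\delta^2I+C\delta^2\,\overline\lambda^{\,1-\alpha}.
$$
This proves (\ref{main}) for small $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tdich}]
The solution is bounded in $H^{\alpha/2}$, so $T=\infty$. It takes values in $\mathcal T_\delta$, and the implicit function theorem gives $|\lambda-1|\lesssim\delta$. Put $c=\lambda^{-\alpha}$, so that $r(y,t)=\lambda^{-\alpha}\ep(y/\lambda,t)$. By (\ref{main}), $\int_0^\infty N^2ds\lesssim\delta^2$, which is the integral estimate.

By (\ref{Y}) and (\ref{lin}), $\|\ep\|_Y$ is Lipschitz and square integrable in $s$, so it tends to zero. Since $\ep$ is bounded in $H^{\alpha/2}$, it follows that $\ep\rightharpoonup0$ in that space and that $N\to0$. Thus $r\rightharpoonup0$, and $x'-c=cb\to0$.

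Finally, test (\ref{eps}) against $Q$. Using $\Lc Q'=0$, (G1) and (\ref{ab}), we get
$$
\frac d{ds}\jb{\ep,Q}=\big(\alpha-\tfrac12\big)\|Q\|^2\,\frac d{ds}\log\lambda+O(N^2).
$$
Since $\jb{\ep,Q}\to0$ and $N^2$ is integrable, $\lambda$ converges when $\alpha<\frac12$.
\end{proof}

\section{Blow-up for the critical fKdV equation}

In this section $\alpha=\frac12$. We first need the variational form of the ``stability of the blow-up'' of \cite{A}. The argument is standard; compare \cite{Me,KMR}.

\begin{lema}\label{tube}
For every $\delta>0$ there is $\beta>0$ such that every nonzero $u\in H^{1/4}$ with $E(u)\le0$ and $\|u\|\le\|Q\|+\beta$ belongs to $\mathcal T_\delta$.
\end{lema}

\begin{proof}
Let $u_n\ne0$ satisfy $E(u_n)\le0$ and $\limsup\|u_n\|\le\|Q\|$. After rescaling, $\|D^{1/4}u_n\|=1$, so $\int u_n^3\ge3$. By Lions' vanishing lemma, after translations and along a subsequence, $u_n\rightharpoonup f\ne0$ in $H^{1/4}$ and $u_n\to f$ almost everywhere.

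Let $r_n=u_n-f$. The Brezis--Lieb lemma gives $E(u_n)=E(f)+E(r_n)+o(1)$. Also $\|f\|^2+\limsup\|r_n\|^2\le\|Q\|^2$. By (\ref{GN}), $E(f)\ge0$, and $E(r_n)\ge c\|D^{1/4}r_n\|^2$ for some $c>0$ and all large $n$. Hence $E(f)=0$ and $\|D^{1/4}r_n\|\to0$.

Using (\ref{GN}) again, we find that $\|f\|=\|Q\|$ and that $f$ is a nonnegative optimizer. So $u_n\to f$ in $H^{1/4}$, and $f=\mu^{1/2}Q(\mu(\cdot+z))$ by (G3). The lemma follows by contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tblow}]
Fix a small $\delta\le\delta_2$, and let $\beta_0$ be given by Lemma \ref{tube}. Then $u(t)\in\mathcal T_\delta$ for all $t<T$. Write $E_0=E(u_0)$.

We have $E(Q+\ep)=\lambda^{1/2}E(u(t))\le\lambda^{1/2}E_0$. Expanding the left side with $E(Q)=0$ and the equation of $Q$, we obtain
$$
\lambda^{1/2}|E_0|\le\jb{\ep,Q}-\frac12\|D^{1/4}\ep\|^2+\frac12\int Q\ep^2+\frac16\int\ep^3 .
$$
By (\ref{GN}), the second term absorbs the last one. By (G1), the other two are $O(N)$. Therefore
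\begin{equation}\label{low}
\lambda^{1/2}|E_0|\lesssim N\lesssim\delta .
\end{equation}
In particular $\lambda\lesssim E_0^{-2}$.

Let $0\le t_0<t_1<T$. Since $dt=\lambda^{3/2}ds$, (\ref{low}) and (\ref{main}) give
$$
E_0^2\,(t_1-t_0)=\int\lambda^{1/2}\,(\lambda E_0^2)\,ds\lesssim\int\lambda^{1/2}N^2ds\lesssim\max_{[t_0,t_1]}\lambda^{1/2}.
$$
Letting $t_1\to T$, we get
\begin{equation}\label{life}
E_0^2\,(T-t_0)\lesssim\sup_{[t_0,T)}\lambda^{1/2}\lesssim|E_0|^{-1}.
\end{equation}
With $t_0=0$, this is $T\le C|E_0|^{-3}$.

Now let $u$ be maximal. By (\ref{orth}), $\|D^{1/4}u(t)\|\approx\lambda(t)^{-1/4}$, so $\liminf_{t\to T}\lambda(t)=0$. The derivative $\frac d{dt}\lambda^{3/2}=\frac32a$ is bounded, by (\ref{ab}). Hence $\lambda(t)^{3/2}\lesssim T-t$, that is,
$$
\|D^{1/4}u(t)\|\gtrsim(T-t)^{-1/6}.
$$
Since the energy is negative, $3\|D^{1/4}u\|^2\le\int u^3\le\|u\|_{L^\infty}\|u_0\|^2$. So $\|u(t)\|_{L^\infty}\to\infty$.

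Finally, by (\ref{life}), for each $t_0<T$ there is $t\in[t_0,T)$ with
$$
\lambda(t)^{1/2}\gtrsim E_0^2(T-t_0)\ge E_0^2(T-t).
$$
At such a time, $\|D^{1/4}u(t)\|\lesssim|E_0|^{-1}(T-t)^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Proposition \ref{exist} and Theorem \ref{tblow} give $T^*\le T\le C|E(u_0)|^{-3}$. Moreover, $\|Q_c\|=\|Q\|$ and
$$
E((1+\epsilon)Q_c)=-\tfrac\epsilon2(1+\epsilon)^2\|D^{1/4}Q_c\|^2<0 .
$$
So $(1+\epsilon)Q_c$ satisfies (\ref{data}) for $0<\epsilon\le\beta_0/\|Q\|$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AL} F. Almgren and E. Lieb, \emph{Symmetric decreasing rearrangement is sometimes continuous}, J. Amer. Math. Soc. 2 (1989).

\bibitem{A} J. Angulo Pava, \emph{Stability properties of solitary waves for fractional KdV and BBM equations}, arXiv:1701.06221.

\bibitem{BZ} N. Burq and M. Zworski, \emph{Geometric control in the presence of a black box}, J. Amer. Math. Soc. 17 (2004).

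\bibitem{CDM} S. Cuccagna, D. Del Santo and M. Maeda, \emph{The virial--Kato method and the asymptotic stability of solitons of the generalized Benjamin, Bona and Mahony equation}, arXiv:2610.41549.

\bibitem{FL} R. Frank and E. Lenzmann, \emph{Uniqueness of non-linear ground states for fractional Laplacians in $\R$}, Acta Math. 210 (2013).

\bibitem{GV} J. Ginibre and G. Velo, \emph{Smoothing properties and existence of solutions for the generalized Benjamin-Ono equation}, J. Differential Equations 93 (1991).

\bibitem{H} I. Herbst, \emph{Spectral theory of the operator $(p^2+m^2)^{1/2}-Ze^2/r$}, Comm. Math. Phys. 53 (1977).

\bibitem{KSt} T. Kapitula and A. Stefanov, \emph{A Hamiltonian--Krein (instability) index theory for solitary waves to KdV-like eigenvalue problems}, Stud. Appl. Math. 132 (2014).

\bibitem{KM} C. Kenig and Y. Martel, \emph{Asymptotic stability of solitons for the Benjamin-Ono equation}, Rev. Mat. Iberoam. 25 (2009).

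\bibitem{KMR} C. Kenig, Y. Martel and L. Robbiano, \emph{Local well-posedness and blow-up in the energy space for a class of $L^2$ critical dispersion generalized Benjamin-Ono equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 28 (2011).

\bibitem{KS} C. Klein and J.-C. Saut, \emph{A numerical approach to blow-up issues for dispersive perturbations of Burgers' equation}, arXiv:1401.1390.

\bibitem{LZ} Z. Lin and C. Zeng, \emph{Instability, index theorem, and exponential trichotomy for linear Hamiltonian PDEs}, Mem. Amer. Math. Soc. 275 (2022).

\bibitem{LPS} F. Linares, D. Pilod and J.-C. Saut, \emph{Remarks on the orbital stability of ground state solutions of fKdV and related equations}, arXiv:1503.03084.

\bibitem{Ma} Y. Martel, \emph{Linear problems related to asymptotic stability of solitons of the generalized KdV equations}, SIAM J. Math. Anal. 38 (2006).

\bibitem{MM} Y. Martel and F. Merle, \emph{Blow up in finite time and dynamics of blow up solutions for the $L^2$-critical generalized KdV equation}, J. Amer. Math. Soc. 15 (2002).

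\bibitem{MMR} Y. Martel, F. Merle and P. Rapha\"el, \emph{Blow up for the critical generalized Korteweg-de Vries equation. I: Dynamics near the soliton}, Acta Math. 212 (2014).

\bibitem{MP} Y. Martel and D. Pilod, \emph{Construction of a minimal mass blow up solution of the modified Benjamin-Ono equation}, Math. Ann. 369 (2017).

\bibitem{Me} F. Merle, \emph{Existence of blow-up solutions in the energy space for the critical generalized KdV equation}, J. Amer. Math. Soc. 14 (2001).

\bibitem{MPV} L. Molinet, D. Pilod and S. Vento, \emph{Low regularity well-posedness of nonlocal dispersive perturbations of Burgers' equation}, arXiv:2506.17801.

\bibitem{OP} S.-J. Oh and F. Pasqualotto, \emph{Gradient blow-up for dispersive and dissipative perturbations of the Burgers equation}, arXiv:2107.07172.

\bibitem{RR} O. Ria\~no and S. Roudenko, \emph{Stability and instability of solitary waves in fractional generalized KdV equation in all dimensions}, arXiv:2210.09159.

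\bibitem{VWW} K. Varholm, E. Wahl\'en and S. Walsh, \emph{On the stability of solitary water waves with a point vortex}, arXiv:1811.08024.

\end{thebibliography}

\end{document}
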